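\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathbf E}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\A{\mathcal A}
\def\H{\mathcal H}
\def\M{\mathcal M}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\m{\mathbf m}
\def\q{\mathbf q}
\def\im{\mathrm i}
\def\dd{\,\mathrm d}
\def\eps{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\phi{\varphi}

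\begin{document}
\title[Weakly non-Hermitian ensembles]{Edge of weakly non-Hermitian ensembles, non-self-adjoint stochastic Airy semigroups and complex white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the edge limits of complex symmetric and complex self-dual Gaussian matrices at weak non-Hermiticity, that is, in the crossovers from the GOE and the GSE to the symmetry classes AI$^\dagger$ and AII$^\dagger$. The method is to take high powers of a spiked tridiagonal model with a dense non-Hermitian perturbation. These converge in Hilbert-Schmidt norm to a non-self-adjoint semigroup, built from the Feynman-Kac operators of Gaudreau Lamarre and Shkolnikov and a complex white noise on the quadrant. The semigroup determines the limits of the rightmost eigenvalues and of their eigenvector overlaps, also in the presence of a critical spike. In the unitary class it provides an operator description of Bender's interpolating Airy process. The underlying estimate yields the bulk limits as well, and for complex symmetric matrices we prove that the edge and bulk limits are universal.
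\end{abstract}

\maketitle

\section{Introduction}

Between Hermitian and fully non-Hermitian random matrices lies the regime of weak non-Hermiticity, discovered by Fyodorov, Khoruzhenko and Sommers \cite{FKS}, in which the eigenvalues leave the real axis by distances comparable to their spacings. The basic examples are the matrices
\begin{equation}\label{eq:elliptic}
G_N+\im\alpha_NG'_N,
\end{equation}
where $G_N$ and $G_N'$ are independent copies of a GOE, GUE or GSE matrix, and $\alpha_N$ is of order $N^{-1/2}$ for the bulk and of order $N^{-1/6}$ for the edge. In the GUE case the eigenvalues are determinantal. Their bulk limit was found in \cite{FKS} and their edge limit by Bender \cite{Be}. We refer to \cite{BL} for the law of the rightmost eigenvalue, to \cite{Os} for bulk universality, and to \cite{AP} for the Pfaffian edge limits of the real and quaternion elliptic Ginibre ensembles.

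\medskip

In the GOE and GSE cases, \eqref{eq:elliptic} is complex symmetric and complex self-dual, respectively. These are the classes AI$^\dagger$ and AII$^\dagger$, which together with the Ginibre class A are expected to exhaust the generic local statistics of non-Hermitian matrices \cite{HKKU}. They differ from the real and quaternion Ginibre classes, and no determinantal or Pfaffian structure is known for them. Sommers, Fyodorov and Titov \cite{SFT} computed, by supersymmetry, the mean density for complex symmetric matrices close to the GOE, and the survey \cite{FS} names the complex symmetric case among the main challenges in weak non-Hermiticity. There is recent progress for maximally non-Hermitian matrices \cite{AFS}, \cite{CXLR} and for the crossover between A and AI$^\dagger$ \cite{CM}, and the thesis \cite{Pa} proposes the GOE and GSE cases of \eqref{eq:elliptic} at weak non-Hermiticity as a next step. As far as we know, even the existence of limiting point processes has been open in these two cases. We settle this problem at the edge and in the bulk.

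\medskip

Our approach comes from the theory of operator limits. For $\beta>0$, let $J_N$ be the Dumitriu-Edelman matrix \cite{DE} with one spike. It is symmetric and tridiagonal, has independent entries $\sqrt{2/\beta}\,g_l$ on the diagonal and $\chi_{(N-l)\beta}/\sqrt\beta$ next to it, with $g_l$ standard Gaussian, and $\sqrt N\ell_N$ is added to its first entry. If $N^{1/3}(1-\ell_N)\to w\in(-\infty,\infty]$, then by \cite{RRV}, \cite{BV} the matrix $N^{1/6}(2\sqrt N-J_N)$ converges to the stochastic Airy operator
\[
\H=-\frac{\mathrm d^2}{\mathrm dx^2}+x+\frac2{\sqrt\beta}W'_x\quad\text{on }L^2([0,\infty)),\qquad f'(0)=wf(0).
\]
Here $W$ is a Brownian motion, and $w=\infty$ means $f(0)=0$. Gorin and Shkolnikov \cite{GS} for $w=\infty$, and Gaudreau Lamarre and Shkolnikov \cite{GLS} for $w\in\R$, reached the edge differently, through powers of order $N^{2/3}$ of tridiagonal matrices. Their limit is the semigroup $\U_T=e^{-T\H/2}$ in the Feynman-Kac form
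\begin{equation}\label{eq:FK}
(\U_Tf)(x)=\E_{R^x}\bigg[\exp\bigg(-\int_0^T\frac{R^x_t}2\dd t-\int_0^\infty\frac{L^a_T}{\sqrt\beta}\dd W_a-w\frac{L^0_T}2\bigg)f(R^x_T)\bigg],
\end{equation}
where $R^x$ is a reflected Brownian motion with local times $L^a_T$, killed at $0$ if $w=\infty$. Unlike the variational method of \cite{RRV}, this idea does not require self-adjointness. It was applied to non-symmetric tridiagonal matrices with self-adjoint limits in \cite{GL}. Here we apply it to matrices whose limit is not self-adjoint.

\medskip

Let $\nu=1,2,4$ and let $G$, $G'$ be independent infinite GOE, GUE, GSE arrays, respectively. Their off-diagonal entries have mean square modulus $1$, and their diagonal entries have variance $2/\nu$. We write the entries as complex $d\times d$ blocks, where $d=1,1,2$, and a subscript $N$ denotes the upper left $N\times N$ corner. Put $V:=G+\im G'$ and add a spike to \eqref{eq:elliptic}:
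\[
X_N:=G_N+\im\alpha_NG_N'+\sqrt{N(1-\alpha_N^2)}\,\ell_N\,e_1e_1^\top\otimes I_d,\qquad 0\le\alpha_N<1.
\]
Write $G_N$ as a sum of two independent Gaussian matrices with relative variances $1-\alpha_N^2$ and $\alpha_N^2$, and tridiagonalize the first of them. The conjugation fixes the spike and preserves the law of $V_N$, which is also the law of $-V_N$. Hence $X_N/\sqrt{1-\alpha_N^2}$ is unitarily equivalent to a copy of
\begin{equation}\label{eq:M}
M_N:=J_N\otimes I_d-\frac{\alpha_N}{\sqrt{1-\alpha_N^2}}\,V_N,
\end{equation}
where $J_N$ has $\beta=\nu$ and is independent of $V$. We study \eqref{eq:M} for all $\beta>0$.

\begin{assumption}\label{ass}
We have $\ell_N\ge0$, $N^{1/3}(1-\ell_N)\to w\in(-\infty,\infty]$ and $N^{1/6}\alpha_N\to\sigma\in[0,\infty)$. The unspiked model corresponds to $\ell_N=0$, $w=\infty$.
\end{assumption}

The rescaled matrix and its high powers are
\[
A_N:=N^{1/6}\big(2\sqrt N-M_N\big),\qquad \M_{T;N}:=\bigg(\frac{2\sqrt N+M_N}{4\sqrt N}\bigg)^{\lfloor2TN^{2/3}\rfloor},\quad T>0.
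\]
The shift by $2\sqrt N$ suppresses the opposite edge of the spectrum. We let matrices act on $L^2([0,\infty))\otimes\C^d$ by identifying $e_l$ with $N^{1/6}\mathbf 1_{[(l-1)N^{-1/3},lN^{-1/3})}$ and extending by zero.

\begin{definition}\label{def}
Let $(\Lambda_q,f_q)$, $q\in\N$ be the eigenvalues and real orthonormal eigenfunctions of $\H$, and let $V$ be independent of $W$. Let $\Pi_n$ be the orthogonal projection onto $\mathrm{span}(f_1,\dots,f_n)\otimes\C^d$, and put $\Xi_n:=\sum_{p,q\le n}f_p\langle f_q,\cdot\rangle\otimes V_{pq}$. For $T>0$, set
\begin{equation}\label{eq:V}
\V_T^{(n)}:=\Pi_n\sum_{j=0}^\infty\Big(-\frac\sigma2\Big)^j\int_{\substack{t_0,\dots,t_j\ge0\\t_0+\dots+t_j=T}}\U_{t_0}\Xi_n\U_{t_1}\cdots\Xi_n\U_{t_j}\dd t_1\cdots\mathrm dt_j,
\end{equation}
and let $\V_T$ be the limit of $\V_T^{(n)}$, in probability and in Hilbert-Schmidt norm.
\end{definition}

\begin{remark}
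The kernels $\Xi_n(x,y)$ are projections of a complex white noise $\Xi$ on $[0,\infty)^2$, which is symmetric for $\nu=1$ and self-dual for $\nu=4$. By \eqref{eq:FK}, the $j$-th term in \eqref{eq:V} describes a reflected Brownian motion that is relocated $j$ times, a jump from $x$ to $y$ having weight $\Xi(x,y)$. By Duhamel's formula, $\V_T^{(n)}=e^{-T\A^{(n)}/2}\Pi_n$, where $\A^{(n)}$ is the restriction of $\H+\sigma\Xi_n$ to the range of $\Pi_n$. The expression $\H+\sigma\Xi$ is only formal, since $\|\Xi_n\,f_q\otimes e_1\|\to\infty$ for every $q$. It is the semigroup that gives it a meaning.
\end{remark}

We begin with the operator limit.

\begin{theorem}\label{thm:powers}
The limit in Definition \ref{def} exists. Under Assumption \ref{ass}, $\M_{T;N}$ converges in distribution to $\V_T$ with respect to the Hilbert-Schmidt norm, jointly for finitely many $T$.
\end{theorem}

Eigenvalues are always counted with algebraic multiplicity, and configurations of points in $\C$ carry the vague topology.

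\begin{proposition}\label{prop:properties}
The operators $\V_T$ have the following properties.
\begin{enumerate}[(a)]
\item The eigenvalues of $\A^{(n)}$ converge in probability to a configuration $\{\zeta_q\}$ with finitely many points in each left half-plane. For every $T>0$, the non-zero eigenvalues of $\V_T$ are almost surely the numbers $e^{-T\zeta_q/2}$.
\item For all $T_1,T_2>0$, almost surely $\V_{T_1}\V_{T_2}=\V_{T_1+T_2}$.
\item Each $\V_T$ is almost surely trace class, and $\E[\Tr\V_T\,|\,W]=d\,\Tr\U_T$, the last trace being taken on $L^2([0,\infty))$.
\item The configuration $\{\zeta_q\}$ is almost surely infinite.
\end{enumerate}
\end{proposition}

We say that random configurations \emph{converge at the edge} if they converge in distribution and, for every $L$, the largest modulus of a point with real part at most $L$ is tight. When the limit is $\{\zeta_q\}$, this implies joint convergence of the ordered real parts, by (a) and (d). For a disc $O$, let $P_N(O)$ be the Riesz projection of $A_N$ for its eigenvalues in $O$.

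\begin{theorem}\label{thm:edge}
Under Assumption \ref{ass}, the eigenvalues of $A_N$ converge at the edge to $\{\zeta_q\}$. For finitely many discs $O$ whose boundaries almost surely miss $\{\zeta_q\}$, the projections $P_N(O)$ converge in distribution in Hilbert-Schmidt norm, jointly with the eigenvalues.

In particular, for $\nu=1,2,4$, as $\lambda$ ranges over the eigenvalues of $X_N$, the points
\begin{equation}\label{eq:edge scaling}
N^{1/6}\Big(2\sqrt N-\frac{\lambda}{\sqrt{1-\alpha_N^2}}\Big)
\end{equation}
converge at the edge to the configuration $\{\zeta_q\}$ with $\beta=\nu$.
\end{theorem}

\begin{remark}
The overlaps $\Tr P_N(O)P_N(O')^*$, which measure the non-orthogonality of eigenvectors, are unitarily invariant. They therefore converge for $X_N$ as well. For $\beta=\nu=2$ and $w=\infty$, comparison with \cite{Be} identifies $\{\zeta_q\}$ with Bender's process, up to an affine change of coordinates. Finite values of $w$ describe the critical window of the spike in all three classes.
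\end{remark}

The estimate behind these results also applies in the bulk.

\begin{theorem}\label{thm:bulk}
Let $\beta=\nu\in\{1,2,4\}$, $\ell_N=0$, $|E|<2$ and $N^{1/2}\alpha_N\to\sigma\in[0,\infty)$. As $\lambda$ ranges over the eigenvalues of $X_N$, the points
\begin{equation}\label{eq:bulk scaling}
N^{1/2}\Big(\frac{\lambda}{\sqrt{1-\alpha_N^2}}-E\sqrt N\Big)
\end{equation}
converge in distribution to an infinite configuration, jointly with the overlaps of discs whose boundaries almost surely miss it. This configuration is the limit in probability of the spectra of $\diag(x_1,\dots,x_n)\otimes I_d+\sigma V_n$, where $x_1,x_2,\dots$ are the points, ordered by modulus, of an independent Sine$_\beta$ process of intensity $\sqrt{4-E^2}/(2\pi)$.
\end{theorem}

For complex symmetric matrices we can remove the Gaussian assumption.

\begin{theorem}\label{thm:univ}
Let $H_N$ and $Y_N$ be independent real symmetric $N\times N$ matrices, each with independent centered entries on and above the diagonal. Suppose that the entries of $H_N$ have a fixed sub-Gaussian law of variance $1$. Suppose that the entries of $Y_N$ have uniformly bounded fourth moments, and variance $1$ off the diagonal. Let $\lambda$ range over the eigenvalues of $H_N+\im\alpha_NY_N$, and take $\beta=\nu=1$, $w=\infty$.
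\begin{enumerate}[(a)]
\item If $N^{1/6}\alpha_N\to\sigma$, the points \eqref{eq:edge scaling} converge at the edge to $\{\zeta_q\}$.
\item If $N^{1/2}\alpha_N\to\sigma$, the points \eqref{eq:bulk scaling} converge in distribution to the configuration of Theorem \ref{thm:bulk}.
\end{enumerate}
\end{theorem}

Our description of the limits does not supply closed formulas.

\begin{problem}
For $\beta=\nu\in\{1,4\}$ and $\sigma>0$, compute the correlation functions of $\{\zeta_q\}$ and the law of $\min_q\Re\zeta_q$.
\end{problem}

Section \ref{sec:occ} contains the main estimate, which bounds a function of a perturbed diagonal matrix in terms of the occupation numbers of paths. In Section \ref{sec:powers} we apply it to high powers and prove Theorem \ref{thm:powers}. In Section \ref{sec:spectra} we pass from operators to eigenvalues, obtaining Proposition \ref{prop:properties} and Theorems \ref{thm:edge} and \ref{thm:bulk}. Section \ref{sec:univ} proves Theorem \ref{thm:univ} by comparison with the Gaussian case. The term by term treatment of \eqref{eq:V} resembles the chaos expansions for directed polymers in \cite{AKQ}. Section \ref{sec:univ} borrows the use of second moments of characteristic polynomials from \cite{BCG}, and relies on the classical link between expected characteristic polynomials and the heat flow (see e.g. \cite{HH}).

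\section{An occupation number estimate}\label{sec:occ}

We work on $\ell^2(\N)\otimes\C^d$ and write $\|\cdot\|_2$ for the Hilbert-Schmidt norm. Three properties of $V$ are needed. Its scalar entries are jointly centered Gaussian with mean square modulus at most $4$. Blocks belonging to different unordered pairs $\{p,q\}$ are independent. Finally, $e^{\im\theta}V$ has the law of $V$ for all $\theta\in\R$.

A \emph{path} is any sequence $\q=(q_0,\dots,q_j)\in\N^{j+1}$, $j\ge0$. Its \emph{occupation vector} $\m(\q)=(m_v)_{v\in\N}$ counts the visits to each $v$, so that $|\m|:=\sum_vm_v=j+1$. For a finitely supported function $c$ of occupation vectors, define
\[
I(c):=\sum_\q c(\m(\q))\,e_{q_0}e_{q_j}^\top\otimes V_\q,\qquad V_\q:=V_{q_0q_1}\cdots V_{q_{j-1}q_j},
\]
with $V_\q=I_d$ if $j=0$, and put $\|c\|_*^2:=\sum_\m32^{|\m|}\,|\m|!\,|c(\m)|^2$.

\begin{proposition}\label{prop:occ}
We have $\E\|I(c)\|_2^2\le\|c\|_*^2$. Hence $I$ extends by continuity to all $c$ with $\|c\|_*<\infty$.
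\end{proposition}

\begin{proof}
Paths of different lengths give orthogonal terms, by rotation invariance, and so do paths with different endpoints. The case $j=0$ is immediate. Let $\q$, $\q'$ have $j\ge1$ steps and the same endpoints.

The trace of $V_\q V_{\q'}^*$ is a sum of $d^{2j}\le4^j$ products of scalar entries. By rotation invariance, Wick's formula pairs each entry of $V_\q$ with an entry of $V_{\q'}^*$. Therefore
\[
\big|\E\Tr V_\q V_{\q'}^*\big|\le16^j\,p(\q,\q'),
\]
where $p(\q,\q')$ is the number of bijections from the steps of $\q'$ to the steps of $\q$ that preserve the unordered pair traversed. If $p(\q,\q')>0$, then the two paths trace the same multigraph between the same endpoints, and so $\m(\q')=\m(\q)=:\m$.

Fix $\q$. A path $\q'$ together with a bijection is a trail from $q_0$ to $q_j$ that uses each labelled edge of this multigraph once. During the $i$-th visit of the trail to $v$, at most $2(m_v-i+1)$ edges at $v$ are still unused. Recording for each $v$ and $i$ which of them is taken next determines the trail. Thus
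\[
\sum_{\q'}p(\q,\q')\le2^{j+1}\prod_vm_v!.
\]
Exactly $(j+1)!/\prod_vm_v!$ paths have occupation vector $\m$. The paths with $j$ steps therefore contribute at most $32^{j+1}(j+1)!\sum_{|\m|=j+1}|c(\m)|^2$.
\end{proof}

Given real numbers $x_q$ and an entire function $\phi$, let $\phi[x_\m]$ be the divided difference of $\phi$ at the nodes $x_q$, each repeated $m_q$ times. Let $D_N=\diag(x_1,\dots,x_N)\otimes I_d$. Cauchy's formula and the Neumann series for the resolvent give
\begin{equation}\label{eq:expansion}
\phi(D_N+\sigma V_N)=I(c),\qquad c(\m)=\sigma^{|\m|-1}\phi[x_\m]\,\mathbf 1\{m_q=0\text{ for }q>N\}.
\end{equation}
The series over path lengths converges for every realization of $V_N$, so its sum agrees with the extension in Proposition \ref{prop:occ} whenever $\|c\|_*<\infty$.

We consider two sets of conditions, with constants $a,K>0$ and $\kappa\in(0,1]$.
\begin{enumerate}[(C1)]
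\item $x_q\ge\kappa q^{3/5}-\kappa^{-1}$ for all $q$, and $|\phi^{(j)}(u)|\le K^{j+1}e^{-au}$ for all $j\ge0$ and all $u$ in an interval containing $0$ and every $x_q$.
\item $|x_q|\ge\kappa q^{3/5}-\kappa^{-1}$ for all $q$, and $|\phi(u+\im v)|\le Ke^{-a|u|^{4/3}+K|v|^{4/3}}$ for all $u,v\in\R$.
\end{enumerate}
The following elementary bound will be used repeatedly:
\begin{equation}\label{eq:sum}
\sum_{q\ge1}(r+q^{3/5})^{-2}\le Cr^{-1/3},\qquad r\ge1.
\end{equation}

\begin{lemma}\label{lem:major}
Let $\mu(\m):=\prod_q(|\m|^{3/4}+q^{3/5})^{-m_q}$ and $\phi_\delta(z):=\phi(\delta z)$. Under (C1) or (C2), there is $K_1=K_1(a,K,\kappa)$ such that
\[
|\phi_\delta[x_\m]|\le\delta^{-1}K_1^{|\m|}\mu(\m),\qquad0<\delta\le1.
\]
Moreover, $\m\mapsto K_1^{|\m|}\mu(\m)$ has finite $\|\cdot\|_*$-norm for every $K_1>0$.
\end{lemma}

\begin{proof}
Let $n=|\m|$, list $\m$ as $q_1,\dots,q_n$, and put $\xi_l=\delta x_{q_l}$ and $r_l=\delta\kappa q_l^{3/5}$. Then $\phi_\delta[x_\m]=\delta^{n-1}\phi[\xi_1,\dots,\xi_n]$ and $n^{3/4}+r_l\ge\delta\kappa(n^{3/4}+q_l^{3/5})$. It is thus enough to prove
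\begin{equation}\label{eq:dd}
|\phi[\xi_1,\dots,\xi_n]|\le C^n\prod_{l}(n^{3/4}+r_l)^{-1}.
\end{equation}

Under (C1) we have $\xi_l\ge r_l-\kappa^{-1}$. The Hermite-Genocchi formula expresses the divided difference as the integral of $\phi^{(n-1)}(\sum_lt_l\xi_l)$ over the simplex $t_l\ge0$, $\sum_lt_l=1$. Hence
\[
|\phi[\xi_1,\dots,\xi_n]|\le K^ne^{a(n+1/\kappa)}\int e^{-a\sum_lt_l(n+r_l)}\dd t.
\]
At each point of the simplex some $t_l$ is at least $1/n$. For such an $l$, the $l$-th exponential factor is at most $n/(a(n+r_l))$, and we integrate the other $n-1$ variables over $[0,\infty)$. The integral is therefore at most $n^2\prod_l(a(n+r_l))^{-1}$, which gives \eqref{eq:dd}.

Under (C2), write the divided difference as $\frac1{2\pi\im}\int\phi(z)\prod_l(z-\xi_l)^{-1}\dd z$ over the two lines $z=u\pm\im\eta$, where $\eta=n^{3/4}$. On these lines $|\phi(z)|\le Ke^{Kn-a|u|^{4/3}}$ and
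\[
\eta+r_l\le\frac2\kappa(\eta+|\xi_l|)\le\frac2\kappa\Big(2+\frac{|u|}\eta\Big)|z-\xi_l|.
\]
By Young's inequality, $(2+|u|/\eta)^n\le2^ne^{n^{1/4}|u|}\le C^ne^{a|u|^{4/3}/2}$. Integrating over $u$ gives \eqref{eq:dd}.

For the last claim, put $b_q=(n^{3/4}+q^{3/5})^{-2}$ and $t=n^{5/4}/2$. Then $tb_q\le1/2$, and $t\sum_qb_q\le Cn$ by \eqref{eq:sum}. Consequently,
\[
n!\sum_{|\m|=n}\mu(\m)^2\le n!\,t^{-n}\prod_q(1-tb_q)^{-1}\le n^nt^{-n}e^{2t\sum_qb_q}\le\big(Cn^{-1/4}\big)^n,
\]
which is summable against every geometric sequence.
\end{proof}

\begin{corollary}\label{cor:conv}
Let $x_{q,N}\to x_q$ for each $q$, let $\sigma_N\to\sigma$, and let the entire functions $\phi_N$ converge to $\phi$ locally uniformly, all of these being deterministic. Suppose that $(x_{q,N})_{q\le N}$ and $\phi_N$ satisfy (C1) or (C2) for large $N$, with constants independent of $N$. Put $D_N=\diag(x_{1,N},\dots,x_{N,N})\otimes I_d$. Then there is an operator $U$, depending only on $(x_q)$, $\sigma$, $\phi$ and $V$, such that
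\[
\E\big\|\phi_N(D_N+\sigma_NV_N)-U\big\|_2^2\to0.
\]
Moreover, $\E\|\phi_N(\delta(D_N+\sigma_NV_N))\|_2^2\le C\delta^{-2}$ for $0<\delta\le1$ and large $N$.
\end{corollary}

\begin{proof}
The coefficients in \eqref{eq:expansion} converge pointwise to $c(\m)=\sigma^{|\m|-1}\phi[x_\m]$. By Lemma \ref{lem:major} and dominated convergence they converge in $\|\cdot\|_*$, so we may take $U=I(c)$. The last bound follows from Proposition \ref{prop:occ} and Lemma \ref{lem:major}.
\end{proof}

\section{Proof of Theorem \ref{thm:powers}}\label{sec:powers}

\subsection{Outline of the argument}

In the eigenbasis of $J_N$, the matrix $A_N$ is a diagonal matrix plus a multiple of $V_N$, and $\M_{T;N}$ is a polynomial in $A_N$ that approximates $e^{-TA_N/2}$. Corollary \ref{cor:conv} can thus be applied conditionally on $J_N$. We need a lower bound on all the rescaled eigenvalues of $J_N$, obtained in Subsection \ref{sub:herm}, and bounds on the derivatives of the polynomial, obtained in Subsection \ref{sub:powers}.

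\subsection{The Hermitian part}\label{sub:herm}

For a real symmetric matrix $H_N$, the \emph{edge scaling} $x_{q,N}$ consists of the eigenvalues of $N^{1/6}(2\sqrt N-H_N)$ in increasing order. The \emph{bulk scaling} consists of the eigenvalues of $N^{1/2}(H_N-E\sqrt N)$ in order of increasing modulus. Let $\mathfrak s_N(z)=\frac1N\Tr(H_N/\sqrt N-z)^{-1}$, and let $\mathfrak s$ be the Stieltjes transform of the semicircle law on $[-2,2]$. We quote the following results.

\begin{proposition}\label{prop:input}
Let $\beta>0$ and $H_N=J_N$.
\begin{enumerate}[(a)]
\item \textup{(\cite{RRV}, \cite{BV}; see also \cite[Section 4]{GLS}.)} Under Assumption \ref{ass}, the edge scaling $x_{q,N}$ and the corresponding normalized eigenvectors $v_{q,N}\in L^2([0,\infty))$ converge in distribution to $\Lambda_q$ and $f_q$, jointly over finitely many $q$ and up to the choice of signs. The $f_q$ form an orthonormal basis.
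\item \textup{(\cite{VV}.)} If $\ell_N=0$, the bulk scaling converges in distribution to the Sine$_\beta$ process of intensity $\sqrt{4-E^2}/(2\pi)$.
\item \textup{(\cite[Theorem 1.1]{BMP}.)} If $\ell_N=0$, there are $C,\eta_0>0$ such that
\begin{equation}\label{eq:LL}
\E\big|\mathfrak s_N(E'+\im\eta)-\mathfrak s(E'+\im\eta)\big|\le\frac C{N\eta},\qquad|E'|\le2,\quad\frac CN\le\eta\le\eta_0.
\end{equation}
\end{enumerate}
\end{proposition}

Put $c_N(z):=\sum_q(x_{q,N}-z)^{-1}$. In the edge scaling let $h_N=N^{2/3}$ and $t_N(u)=-N^{1/3}\,\overline{\mathfrak s(2+\im u/h_N)}$. In the bulk scaling let $h_N=N$ and $t_N(u)=\mathfrak s(E+\im u/h_N)$. In both cases, \eqref{eq:LL} and the formula $\mathfrak s(z)=(-z+\sqrt{z^2-4})/2$ give
\begin{equation}\label{eq:LL2}
\E|c_N(\im u)-t_N(u)|\le C/u,\qquad\Im t_N(u)\le C\sqrt u,\qquad C\le u\le\eta_0h_N.
\end{equation}
Let $\kappa_N$ be the largest $\kappa\in(0,1]$ such that $\kappa q^{3/5}-\kappa^{-1}$ is, for all $q\le N$, a lower bound for $x_{q,N}$ (edge scaling) or for $|x_{q,N}|$ (bulk scaling).

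\begin{lemma}\label{lem:envelope}
Suppose that \eqref{eq:LL} holds and, in the edge scaling, that $x_{1,N}$ is tight. Then $1/\kappa_N$ is tight. The same conclusion holds for the edge scaling of $J_N$ under Assumption \ref{ass}.
\end{lemma}

\begin{proof}
The count $n_N(u)=\#\{q:|x_{q,N}|\le u\}$ is increasing in $u$ and at most $\min(N,2u\Im c_N(\im u))$. So \eqref{eq:LL2} gives $\E\,n_N(u)\le Cu^{3/2}$ for all $u\ge1$. Summing over dyadic $u$ shows that $\Theta_N=1+\sup_{u\ge1}u^{-5/3}n_N(u)$ has bounded expectation. In the bulk scaling, $q\le\Theta_N(1+|x_{q,N}|)^{5/3}$. In the edge scaling, $q\le\Theta_N(1+2|x_{1,N}|+x_{q,N})^{5/3}$. This proves the first claim.

Adding a spike is a rank one perturbation. By interlacing, $x_{q+1,N}$ is at least the $q$-th point of the unspiked model, and $x_{1,N}$ is tight by Proposition \ref{prop:input}(a). The second claim follows.
\end{proof}

\subsection{Convergence of the powers}\label{sub:powers}

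It suffices to prove that every subsequence has a further subsequence converging to the stated limit. With probability tending to $1$, the smallest eigenvalue of $J_N$ exceeds $-3\sqrt N$. This follows from $\ell_N\ge0$, the symmetry of the unspiked spectrum, and Proposition \ref{prop:input}(a). Using also Lemma \ref{lem:envelope} and the Skorokhod representation theorem, we pass to a subsequence and a coupling in which, almost surely,
\[
x_{q,N}\to\Lambda_q,\qquad v_{q,N}\to f_q,\qquad\kappa:=\inf_N\kappa_N>0,\qquad x_{N,N}\le5N^{2/3}\text{ eventually}.
\]
We condition on these data. Note that $\Lambda_q\ge\kappa q^{3/5}-\kappa^{-1}$.

Let $F_N$ map $e_q$ to $v_{q,N}$ for $q\le N$ and to $0$ for $q>N$. Let $F$ map $e_q$ to $f_q$, and tensor both maps with $I_d$. The law of $V_N$ is invariant under real orthogonal conjugations. We may therefore use a single array $V$, independent of the data, to realize
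\[
A_N=F_N(D_N+\sigma_NV_N)F_N^*,\qquad\sigma_N=\frac{N^{1/6}\alpha_N}{\sqrt{1-\alpha_N^2}}\to\sigma.
\]

Fix $T>0$ and let $\phi(z)=e^{-Tz/2}$. Both $\phi$ and $z\phi(z)$ satisfy (C1) on $[-\kappa^{-1},\infty)$. Corollary \ref{cor:conv}, applied to the sequence $(\Lambda_q)$ itself, gives Hilbert-Schmidt limits
\begin{equation}\label{eq:trunc}
\V_T^{(n)}\to\V_T,\qquad\A^{(n)}\V_T^{(n)}\to\V_T'
\end{equation}
in mean square, conditionally on $W$. In particular, $\V_T$ exists.

Next, $\M_{T;N}=\phi_N(A_N)$, where
\[
\phi_N(z)=(1-\eps z)^k,\qquad\eps=\tfrac14N^{-2/3},\qquad k=\lfloor2TN^{2/3}\rfloor.
\]
Clearly $\phi_N\to\phi$ locally uniformly, and $T/4\le k\eps\le T/2$ for large $N$. For $u\in[-\kappa^{-1},5N^{2/3}]$ we have $\eps u\le5/4$, and hence $|1-\eps u|\le e^{-\eps u}$. For $j\le k$ this yields
\[
|\phi_N^{(j)}(u)|\le(k\eps)^je^{-(k-j)\eps u}\le\Big(\frac T2e^{5/4}\Big)^je^{T/(2\kappa)}e^{-Tu/4},
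\]
and the higher derivatives vanish. By the Leibniz rule, $\phi_N$ and $z\phi_N(z)$ both satisfy (C1) with $a=T/8$ and with $K$ independent of $N$. Corollary \ref{cor:conv} shows that these two functions of $D_N+\sigma_NV_N$ converge to $F^*\V_TF$ and $F^*\V_T'F$.

The contractions $F_N$ converge strongly to $F$. Thus $\|F_NBF_N^*-FBF^*\|_2\to0$ for every Hilbert-Schmidt operator $B$, as one sees by approximating $B$ with finite matrices. We conclude that, in our coupling,
\begin{equation}\label{eq:pair}
\M_{T;N}\to\V_T,\qquad A_N\M_{T;N}\to\V_T'
\end{equation}
in probability with respect to $\|\cdot\|_2$. The coupling does not depend on $T$, so the theorem follows.\qed

\section{Spectra of the limiting operators}\label{sec:spectra}

The map $z\mapsto e^{-Tz/2}$ is not injective, so the first limit in \eqref{eq:pair} alone does not locate the eigenvalues of $A_N$. The second limit removes the ambiguity.

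\begin{lemma}\label{lem:spectral}
Let $B_N$ be operators on finite-dimensional subspaces of a Hilbert space, and let the entire functions $\phi_N$ converge to $\phi$ locally uniformly. Suppose that $U_N=\phi_N(B_N)$ and $U_N'=B_N\phi_N(B_N)$, extended by zero, converge in norm to $U$ and $U'$. Let $r>0$ not be the modulus of an eigenvalue of $U$.

Then the eigenvalues of $B_N$ in $\{|\phi_N|>r\}$ converge to a finite multiset $Z_r$, and $\phi(Z_r)$ is the multiset of eigenvalues of $U$ of modulus greater than $r$. For each point of $Z_r$, the Riesz projection of $B_N$ for the eigenvalues approaching that point converges in Hilbert-Schmidt norm. All the limits are determined by $U$, $U'$ and $r$.
\end{lemma}

\begin{proof}
The operator $U$ is compact. Let $\Gamma$ be the boundary of the annulus $r<|\lambda|<1+r+\sup_N\|U_N\|$, and let $P_N$ be the Riesz projection of $B_N$ for the set $\{|\phi_N|>r\}$. For large $N$,
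\[
P_N=\frac1{2\pi\im}\int_\Gamma(\lambda-U_N)^{-1}\dd\lambda,\qquad B_NP_N=U_N'\,\frac1{2\pi\im}\int_\Gamma\lambda^{-1}(\lambda-U_N)^{-1}\dd\lambda.
\]
Both operators converge in norm, to the same expressions in $U$ and $U'$. The rank of $P_N$ is therefore eventually constant, and both converge in trace norm. Thus all power sums of the eigenvalues of $B_N$ on the range of $P_N$ converge, and so do these eigenvalues. The claim about $\phi(Z_r)$ follows in the same way from the convergence of $U_NP_N$. For the last claim, take a large constant $R$ and integrate the resolvent of the norm convergent sequence $B_NP_N+R(1-P_N)$ over small circles around the points of $Z_r$.
\end{proof}

When the hypotheses of the lemma hold only in probability, we apply it along almost surely convergent subsequences.

\begin{proof}[Proof of Proposition \ref{prop:properties}]
(a) Apply Lemma \ref{lem:spectral} to \eqref{eq:trunc}. The set $\{|\phi|>r\}$ is a left half-plane, and these half-planes exhaust $\C$ as $r\downarrow0$. This gives a configuration with the stated properties for the given $T$. As the limit of the spectra of $\A^{(n)}$, it does not depend on $T$.

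(b) The identity holds for $\V^{(n)}$ and passes to the limit.

(c) We condition on $W$. By (b), $\V_T=\V_{T/2}^2$ is trace class, and by \eqref{eq:trunc}, $\Tr\V_T^{(n)}\to\Tr\V_T$ in $L^1$. In \eqref{eq:expansion}, all paths with at least one step have mean zero, by rotation invariance. So $\E\Tr\V_T^{(n)}=d\sum_{q\le n}e^{-T\Lambda_q/2}$, and we let $n\to\infty$.

(d) We still condition on $W$. The differential of $V_n\mapsto\Tr\V_T^{(n)}$ is $B\mapsto-\frac{\sigma T}2\Tr(F^*\V_T^{(n)}FB)$. The Gaussian Poincar\'e inequality and the last bound of Corollary \ref{cor:conv}, with $\delta=T/2$, give
\[
\mathrm{Var}\big(\Tr\V_T^{(n)}\big)\le CT^2\,\E\big\|\V_T^{(n)}\big\|_2^2\le C,\qquad T\le1.
\]
By Fatou's lemma the same bound holds for $\Tr\V_T$. Its mean tends to infinity as $T\downarrow0$, by (c). Hence $|\Tr\V_{1/m}|\to\infty$ in probability as $m\to\infty$. On the other hand, $\Tr\V_{1/m}=\sum_qe^{-\zeta_q/(2m)}$ by (a) and Lidskii's theorem. This stays bounded on the event that there are finitely many $\zeta_q$, so the event has probability zero.
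\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Take $T=1$ and apply Lemma \ref{lem:spectral} to \eqref{eq:pair}. The limits $\V_1$ and $\V_1'$ are those of \eqref{eq:trunc}, so $Z_r$ consists of the $\zeta_q$ with $|e^{-\zeta_q/2}|>r$. For $L>0$, large $N$ and every $z$ with $\Re z\le L$, we have
\[
|\phi_N(z)|\ge(1-\eps L)^k\ge e^{-L}.
\]
Choose $r<e^{-L}$. Then every eigenvalue of $A_N$ with real part at most $L$, whatever its imaginary part, is among those converging to $Z_r$. Since $L$ is arbitrary, this gives convergence at the edge. The lemma also gives the convergence of the projections. The statement about $X_N$ follows from \eqref{eq:M}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bulk}]
We replace the exponential by $\psi(z)=\int_\R e^{\im tz-t^4}\dd t$. Shift the contour to $\R+\im s$ and use $\Re(t+\im s)^4\ge t^4/2-17s^4$ to get
\[
|\psi(u+\im v)|\le Ce^{-su+17s^4+C|v|^{4/3}},\qquad s\in\R.
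\]
Optimizing over $s$ shows that $\psi$ obeys the bound in (C2). So do $z\psi(z)$, $\psi\psi'$ and their dilates.

By \eqref{eq:M}, the points \eqref{eq:bulk scaling} are the eigenvalues of a matrix unitarily equivalent to $D_N+\sigma_NV_N$, where $D_N$ is formed from the bulk scaling of $J_N$ and $\sigma_N\to\sigma$. By Proposition \ref{prop:input}(b) and Lemma \ref{lem:envelope}, along subsequences we may assume that $x_{q,N}\to x_q$ and $\inf_N\kappa_N>0$ almost surely. Apply Corollary \ref{cor:conv} to $\psi(\delta z)$ and $z\psi(\delta z)$, both for these matrices and for $\diag(x_1,\dots,x_n)\otimes I_d+\sigma V_n$. The limits agree. We have $|\psi(\delta z)|>\psi(0)/2>0$ on a disc of radius $c/\delta$ about $0$. Lemma \ref{lem:spectral}, with $\delta\downarrow0$, therefore gives the convergence of the eigenvalues and of the Riesz projections, hence of the overlaps.

To see that the limit is infinite, repeat the proof of Proposition \ref{prop:properties}(c), (d) with $\psi(\delta z)^2$ in place of $e^{-Tz/2}$. Given $(x_q)$, the trace has mean $d\sum_q\psi(\delta x_q)^2$, which tends to infinity as $\delta\downarrow0$ since $\psi$ is real on $\R$. Its variance stays bounded, because the derivative of $\psi(\delta z)^2$ is $2\delta(\psi\psi')(\delta z)$.
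\end{proof}

\section{Complex symmetric matrices with general entries}\label{sec:univ}

Throughout this section we use the following consequence of the completeness of the Prokhorov metric. Suppose that, for every $\eps>0$, a sequence of laws on a Polish space is eventually within distance $\eps$ of some fixed law. Then it converges, and its limit is determined by these fixed laws. We call this the \emph{approximation principle}.

We first treat a deterministic Hermitian part.

\begin{proposition}\label{prop:det}
Let $B_N$ be deterministic real symmetric $N\times N$ matrices with eigenvalues $x_{q,N}$ and real orthonormal eigenvectors $v_{q,N}$. Suppose that $|x_{q,N}|\ge\kappa q^{3/5}-\kappa^{-1}$, and that $x_{q,N}\to x_q$ and $\|v_{q,N}\|_\infty\to0$ for each $q$. Let $Y_N$ be as in Theorem \ref{thm:univ}, let $s_N\to\sigma$, and put $c_N(z)=\Tr(B_N-z)^{-1}$. Then the eigenvalues of
\begin{equation}\label{eq:centered}
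B_N+\im s_NY_N-s_N^2c_N(\im)
\end{equation}
converge in distribution, and the limit law depends only on $(x_q)$ and $\sigma$. If also $x_{q,N}\ge-\kappa^{-1}$ for all $q$ and $N$, then they converge at the edge.
\end{proposition}

\begin{proof}
We mostly omit the index $N$, and all constants are independent of it.

\smallskip\noindent\textit{Step 1: the heat flow.} Let $G$ be an independent GOE matrix. The expectation of a $k\times k$ minor of $G$ vanishes unless the minor is principal and $k$ is even, in which case it equals $(-1)^{k/2}(k-1)!!$. Expanding in minors gives $\E_G\det(B'-sG-z)=e^{-s^2\partial_z^2/2}\det(B'-z)$ for every matrix $B'$. So the polynomials
\[
P(z)=\det(B+\im sY-z),\qquad Q(z)=\E_G\det\big(B+\im s(Y+\im G)-z\big)
\]
satisfy $P(z)=\E_gQ(z+sg)$, with $g$ a standard Gaussian variable. In the eigenbasis of $B$,
\[
Q(z)=\sum_{S\subset\{1,\dots,N\}}(\im s)^{|S|}\omega_S\prod_{q\notin S}(x_{q,N}-z),\qquad\omega_S=\E_G\det\big[v_p^\top(Y+\im G)v_q\big]_{p,q\in S}.
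\]
For $b\in\C^N$, with $\|b\|$ its Euclidean norm, define
\[
\Psi(b;y)=e^{y\sum_qb_q}\sum_S(\im s)^{|S|}\omega_S\prod_{q\in S}b_q\prod_{q\notin S}(1-b_qy),\qquad\Phi(b;y)=\E_g\Psi(b;y+sg).
\]
If $u$ is not an eigenvalue of $B$ and $b_q(u)=(x_{q,N}-u)^{-1}$, then $Q(u+y)=\det(B-u)e^{-c_N(u)y}\Psi(b(u);y)$. A shift of the Gaussian integral now gives
\begin{equation}\label{eq:key}
P\big(u+s^2c_N(u)+y\big)=\det(B-u)\,e^{-c_N(u)y-s^2c_N(u)^2/2}\,\Phi(b(u);y).
\end{equation}

\smallskip\noindent\textit{Step 2: second moments.} We claim that, for all coefficients $a_S$,
\begin{equation}\label{eq:minors}
\E\Big|\sum_Sa_S\omega_S\Big|^2\le2\sum_SC_1^{|S|}\,|S|!\,|a_S|^2.
\end{equation}
Consider first the sets of a fixed size $k$. By the Cauchy-Binet formula,
\[
\sum_{|S|=k}a_S\omega_S=\sum_{|I|=|J|=k}\Gamma_{IJ}\,\E_G\det(Y+\im G)_{I,J},\qquad\sum_{I,J}|\Gamma_{IJ}|^2=\sum_{|S|=k}|a_S|^2,
\]
where $\Gamma=\sum_Sa_Sv_Sv_S^\top$ and the vectors $v_S=\bigwedge_{q\in S}v_q$ are orthonormal. Expand each minor over the $k!$ bijections $\pi:I\to J$. After taking $\E_G$, each term is, up to sign, a product over the unordered pairs $\{i,\pi(i)\}$. The factor is $Y_{ij}^2-1$ if the pair $\{i,j\}$ is used in both directions, and $Y_{ij}$ otherwise.

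These factors are independent, centered and bounded in $L^2$. Terms with different sets of pairs are thus orthogonal, and at most $3^k$ triples $(I,J,\pi)$ share a given set of pairs. The second moment is therefore at most $C^kk!\sum_{|S|=k}|a_S|^2$. The Cauchy-Schwarz inequality over $k$, with weights $2^k$, gives \eqref{eq:minors}.

Fix $\delta_0>0$ with $\delta_0^2\max(C_1,4)\sup_Ns_N^2\le1/2$, and let $\|b\|\le\delta_0$. Inserting $k!=\int_0^\infty t^ke^{-t}\dd t$ into \eqref{eq:minors}, we find
\[
\E|\Psi(b;y)|^2\le2\int_0^\infty e^{-t}\prod_q\Big[\big(|1-b_qy|^2+C_1s^2t|b_q|^2\big)e^{2\Re(b_qy)}\Big]\dd t\le4e^{\|b\|^2|y|^2}.
\]
Here we used $1+\xi\le e^\xi$ to bound the $q$-th factor by $\exp(|b_q|^2(|y|^2+C_1s^2t))$.

Let $\Psi^{(n)}$ and $\Phi^{(n)}$ retain only the sets $S\subset\{1,\dots,n\}$. Every omitted set contains some $p>n$. We may thus bound $\E|\Psi-\Psi^{(n)}|^2$ by the sum over $p>n$ of the same integral, with its $p$-th factor replaced by $C_1s^2t|b_p|^2e^{2|b_py|}$. This gives $Ce^{2\|b\|^2|y|^2}\sum_{p>n}|b_p|^2$. Now integrate over $g$ using Minkowski's inequality and $s^2\|b\|^2\le1/8$, and apply the sub-mean inequality in $y$. For every $R$, we obtain
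\begin{equation}\label{eq:Phi}
\E\sup_{|y|\le R}|\Phi(b;y)|^2\le C_R,\qquad\E\sup_{|y|\le R}\big|\Phi(b;y)-\Phi^{(n)}(b;y)\big|^2\le C_R\sum_{p>n}|b_p|^2.
\end{equation}
The $L^2$-valued function $\tau\mapsto\Phi(\tau b;0)$ is holomorphic, equals $1$ at $\tau=0$, and is bounded for $|\tau|\,\|b\|\le\delta_0$. By the Schwarz lemma,
\begin{equation}\label{eq:one}
\E|\Phi(b;0)-1|^2\le C\|b\|^2.
\end{equation}

\smallskip\noindent\textit{Step 3: convergence.} Take $u=\im\rho$ with $\rho$ large. By \eqref{eq:sum}, $\|b(u)\|^2\le C\rho^{-1/3}\le\delta_0^2$. By dominated convergence, $b(u)$ converges in $\ell^2$ as $N\to\infty$, and $c_N(u)-c_N(\im)=(u-\im)\sum_qb_q(u)b_q(\im)$ converges too. The limits depend only on $(x_q)$ and $\rho$.

Fix $n$. The entries of $[v_p^\top Yv_q]_{p,q\le n}$ are linear forms in the entries of $Y$ with uniformly small coefficients. Their covariances are those of the GOE, up to an error $O(\max_{q\le n}\|v_q\|_\infty^2)$ coming from the diagonal of $Y$. By Lyapunov's theorem this matrix converges in distribution to the $n\times n$ GOE. By the orthogonal invariance of $G$, each $\omega_S$ with $S\subset\{1,\dots,n\}$ is a polynomial in this matrix that does not depend on $N$.

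The coefficient of $\omega_S$ in $\Phi^{(n)}(b(u);\cdot)$ is a deterministic entire function. It converges locally uniformly, by the $\ell^2$ convergence of $b(u)$ and the bound $|(1-\xi)e^\xi|\le e^{|\xi|^2/2}$. So $\Phi^{(n)}(b(u);\cdot)$ converges in distribution. By \eqref{eq:Phi} and the approximation principle, $\Phi(b(u);\cdot)$ converges in distribution to an entire function whose law depends only on $(x_q)$, $\sigma$ and $\rho$. By \eqref{eq:one}, this function vanishes identically with probability at most $C\rho^{-1/3}$.

According to \eqref{eq:key}, the eigenvalues of \eqref{eq:centered} are the zeros of $\Phi(b(u);\cdot)$ shifted by $u+s^2(c_N(u)-c_N(\im))$. By Hurwitz's theorem, the zero set depends continuously on a function that is not identically zero. The law of the eigenvalues is thus eventually within distance $C\rho^{-1/3}$ of a fixed law, determined by $(x_q)$, $\sigma$ and $\rho$. Letting $\rho\to\infty$ and applying the approximation principle proves the first assertion.

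\smallskip\noindent\textit{Step 4: distant eigenvalues.} Assume $x_{q,N}\ge-\kappa^{-1}$, and for large $\rho$ let $\Omega=\{|u|\ge\rho,\ |\arg u|\ge\pi/4\}$. On the larger region $\{|u|\ge\rho/2,\ |\arg u|\ge\pi/8\}$ we have $|x_{q,N}-u|\ge c(|x_{q,N}|+|u|)$. Hence $\|b(u)\|^2\le C|u|^{-1/3}$ there, by \eqref{eq:sum}, and $\Phi(b(u);0)$ is holomorphic in $u$. Cover each dyadic shell of $\Omega$ by a bounded number of discs of comparable radius. Then \eqref{eq:one} and the sub-mean inequality give
\[
\E\sup_{u\in\Omega}|\Phi(b(u);0)-1|^2\le C\sum_{l\ge0}(2^l\rho)^{-1/3}\le C\rho^{-1/3}.
\]
By \eqref{eq:key}, outside an event of probability $C\rho^{-1/3}$, the matrix \eqref{eq:centered} has no eigenvalue of the form $u+e(u)$ with $u\in\Omega$, where $e(u)=s^2(c_N(u)-c_N(\im))$. Moreover,
\[
|e(u)|\le s^2|u-\im|\,\|b(u)\|\,\|b(\im)\|\le C|u|^{5/6},\qquad u\in\Omega.
\]
Given $L$, take $\rho$ large and let $\Re\zeta\le L$ and $|\zeta|\ge2\rho$. The disc $|u-\zeta|\le|\zeta|/4$ lies in $\Omega$, and $|e(u)|<|\zeta|/4$ on it. By Rouch\'e's theorem, $\zeta=u+e(u)$ for some $u$ in this disc. So, with probability at least $1-C\rho^{-1/3}$, no such $\zeta$ is an eigenvalue. This is the required tightness.
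\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
We use four known facts about $H_N$, all of which also hold for the GOE.
\begin{enumerate}[(i)]
\item The bound \eqref{eq:LL} holds \cite[Theorem 1.1]{GNT}.
\item The largest coordinate, in absolute value, of all the normalized eigenvectors tends to $0$ in probability \cite{EYY}.
\item The edge scaling has the same finite-dimensional limits as for the GOE \cite{BEY}, \cite{LY}.
\item At each fixed $|E|<2$, the correlation functions of the bulk scaling converge weakly to those of the GOE limit \cite{BEYY}. These determine the Sine$_1$ process, so the bulk scaling converges to it in distribution.
\end{enumerate}

In case (a), let $B_N=N^{1/6}(2\sqrt N-H_N)$, $s_N=N^{1/6}\alpha_N$ and $c^\circ_N=N^{1/3}$, and replace $Y_N$ by $-Y_N$. In case (b), let $B_N=N^{1/2}(H_N-E\sqrt N)$, $s_N=N^{1/2}\alpha_N$ and $c^\circ_N=0$. By Lemma \ref{lem:envelope}, $1/\kappa_N$ is tight.

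To control the centering in \eqref{eq:centered}, fix a large $u>0$ and write
\[
c_N(\im)-c^\circ_N=\big(c_N(\im)-c_N(\im u)\big)+\big(c_N(\im u)-t_N(u)\big)+\big(t_N(u)-c^\circ_N\big).
\]
The first bracket is a sum of terms bounded by $C_u(1+x_{q,N}^2)^{-1}$. By the tightness of $1/\kappa_N$, it converges jointly with $(x_{q,N})_q$ to a function of the limiting sequence. The second bracket is at most $C/u$ in $L^1$, by \eqref{eq:LL2}. The third is deterministic and converges. By the approximation principle, the pair $\big((x_{q,N})_q,\,c_N(\im)-c^\circ_N\big)$ converges in distribution, with the same limit as for the GOE.

Along subsequences, we couple the matrices $H_N$ so that almost surely this pair converges, $\inf_N\kappa_N>0$, and the eigenvectors tend to $0$ in $\|\cdot\|_\infty$. Now apply Proposition \ref{prop:det} conditionally on the $H_N$. The eigenvalues $z$ of $B_N+\im s_NY_N-s_N^2c^\circ_N$ converge in distribution, and in case (a) they converge at the edge. The limit law is the same as when $H_N$ and $Y_N$ are GOE matrices.

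Finally, expand $(1-\alpha_N^2)^{-1/2}$. The points \eqref{eq:edge scaling} are the images of the $z$ under a deterministic affine map that tends to $z\mapsto z-\sigma^4/4$. For the points \eqref{eq:bulk scaling}, the map tends to $z\mapsto z+E\sigma^2/2$. These points therefore have the same limits as in the Gaussian case, which are given by Theorems \ref{thm:edge} and \ref{thm:bulk}.
\end{proof}

\end{document}
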